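\documentclass[oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{The zero-range speed process in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Amir, Busani, Gon\c{c}alves and Martin constructed the speed process of the constant-rate totally asymmetric zero-range process on $\Z$ from a coupling with the exclusion process. We consider the multi-type zero-range process on $\Z^d$, for any $d$, any finite-range jump law with mean $m$, and any bounded concave rate. Particles are ranked by their initial position along a direction $n$. If $m\cdot n>0$, every particle almost surely has a random speed, so the speed process exists, and we find its intensity. If $m\cdot n<0$, every particle has the speed of the shock. If $m\cdot n=0$ and $m\ne0$, almost surely no particle has a speed. In this case we prove an invariance principle, with a self-similar diffusion as the limit. The proofs use no integrability. Their main tool is an energy inequality, which comes from the fact that no subset of the particles can jump faster than a zero-range process of the same density.
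\end{abstract}

\maketitle

\section{introduction}

A second-class particle is the discrepancy between two copies of an attractive particle system that differ by one particle. It is the microscopic counterpart of a characteristic of the hydrodynamic equation. At a rarefaction fan many characteristics leave the same point, and the particle has to choose among them. For the totally asymmetric simple exclusion process (TASEP), Ferrari and Kipnis \cite{FK} showed that its position $X(t)$, divided by $t$, converges in law to a uniform point of the fan. Mountford and Guiol \cite{MG}, and Ferrari and Pimentel \cite{FP}, proved that the limit
\[
\lim_{t\to\infty}t^{-1}X(t)
\]
exists almost surely; see also \cite{FMP}. This allowed Amir, Angel and Valk\'o \cite{AAV} to give every site a particle of its own class and to study all the speeds at once. The resulting object is the TASEP speed process.

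Speed processes have since been constructed for a few other models. Building on \cite{G}, Amir, Busani, Gon\c{c}alves and Martin \cite{ABGM} treated the constant-rate totally asymmetric zero-range process (TAZRP), by mapping it to the TASEP. Aggarwal, Corwin and Ghosal \cite{ACG} treated the partially asymmetric exclusion process, and Drillick and Haunschmid-Sibitz \cite{DH} the stochastic six-vertex model. A half-space version is conjectured in \cite{BT}. For limits in law, see Bal\'azs and Nagy \cite{BN} and the recent paper \cite{BD}. Away from fans, second-class particles in one dimension are known to follow characteristics and shocks \cite{F,R95}.

All these works are one-dimensional. Their almost sure results use last-passage percolation or exact formulas, together with the order of the line. In higher dimensions the hydrodynamic limit is known \cite{R91}, but it does not control a single particle, and those tools are missing. To our knowledge, the published literature contains no almost sure limit for a second-class particle in a rarefaction fan in dimension $d\ge2$.

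In this paper we decide when the speed process exists for zero-range processes on $\Z^d$ with bounded concave rates. Let $m\neq0$ be the mean jump, and let the second-class particle start on an interface with normal $n$ between two densities. We show that it has a speed almost surely if $m\cdot n\neq0$, and that almost surely it has none if $m\cdot n=0$. The last case cannot occur on the line. There the interface widens diffusively, and the particle keeps moving between its dense and its sparse side. It spends a positive fraction of its age at each visit, so $X(t)/t$ converges in law to a non-constant limit but never settles. For example, let the rate be constant and let particles on $\Z^2$ jump up or right with equal probability. Speeds exist for $n=(1,1)$ and do not exist for $n=(1,-1)$.

Our approach treats all particles together. Let $j(r)$ be the mean jump rate of a site in equilibrium at density $r$. Choose any translation-invariant subset of the particles, of density $r$. We show that in the long run it makes at most $j(r)$ jumps per site and unit time, whatever the priorities are. Applied to the fastest particles, this bounds the sum of the squared velocities over any long time interval. In a fan, the average velocities over the whole of $[0,T]$ already attain the bound. By strict convexity of the square, almost every trajectory must then be straight. When $m\cdot n=0$, the same bound identifies the velocity of a particle as a function of its position.

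Several ingredients have precedents. The bound on subsets resembles the description of achievable performance in multi-class queues \cite{CM}. Its proof uses the monotonicity of queueing networks in their service rates \cite{SY}, with stacks of instructions as in \cite{DF}, and a quantitative form of the one-block estimate of \cite{GPV}. Energies of trajectories were used for limits of permutations in \cite{RVV}, and mass transport was applied to speeds in \cite{ABGM}. When $m\cdot n=0$ we use Yau's relative entropy method \cite{Y}, which Benois, Koukkous and Landim \cite{BKL} applied on the torus to profiles that are constant along the drift. An invariance principle out of equilibrium for a tagged particle, without priorities, is proved in \cite{JLS}.

Section \ref{sec:main} defines the model and states the results. Section \ref{sec:mt} collects basic identities. Section \ref{sec:flux} bounds the flux of a zero-range process out of equilibrium, and Section \ref{sec:energy} deduces the energy inequality. Sections \ref{sec:fan}, \ref{sec:shock} and \ref{sec:orth} treat the three signs of $m\cdot n$.

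\section{main results}\label{sec:main}

Fix $d\ge1$ and a finitely supported probability $p$ on $\Z^d\setminus\{0\}$ whose support generates the group $\Z^d$. Put $m=\sum_z zp(z)$. Let $g:\N_0\to[0,1]$ be non-decreasing and concave, with $g(0)=0$ and $g(\infty):=\lim_k g(k)=1$. Examples are the constant rate $\mathbf 1_{k\geq1}$, the rates $1-q^k$, and the multi-server rates $\min(k/k_0,1)$. The zero-range process (ZRP) has generator
\[
Lf(\eta)=\sum_{x,z}p(z)\,g(\eta_x)\big(f(\eta-\dd_x+\dd_{x+z})-f(\eta)\big),
\]
where $\dd_x$ is the configuration with a single particle at $x$. For each density $r\ge0$ it has an invariant product measure $\nu_r$, whose marginal has mean $r$ and satisfies
\[
\nu_r(k)\ \propto\ \frac{\varphi^k}{g(1)\cdots g(k)},\qquad \varphi=j(r):=\E_{\nu_r}g(\eta_0).
\]
The function $j$ increases smoothly from $j(0)=0$ to $j(\infty)=1$. It is strictly concave (Lemma \ref{lem:conc}), and $0<j'\le j'(0)=g(1)\le1$.

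In the \emph{multi-type ZRP} the particles are totally ordered by strength. A particle that shares its site with exactly $k$ stronger particles jumps at rate $g(k+1)-g(k)$, and its displacement has law $p$. If there are infinitely many stronger particles at its site, it does not move. Any set of particles that is stronger than all the rest then evolves as a ZRP.

We now describe the initial condition. Fix $n\in\R^d\setminus\{0\}$. Write $z\prec z'$ if $z\cdot n<z'\cdot n$, and break ties lexicographically. This is a translation-invariant total order on $\Z^d$. Fix densities $0\le\lambda<\rho\le\infty$. Independently for each site $z$, let $\kappa_z^\lambda\le\kappa_z^\rho$ be the quantile coupling of the marginals of $\nu_\lambda$ and $\nu_\rho$, with $\kappa_z^\infty=\infty$. Place the particles $(z,i)$, $0\le i<\kappa^\rho_z$, at $z$.
\begin{itemize}
\item Those with $i<\kappa_z^\lambda$ are \emph{first-class}. They are stronger than all others.
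\item The others are \emph{ranked}. Among them, $(z,i)$ is stronger than $(z',i')$ if $z\prec z'$, or if $z=z'$ and $i<i'$.
\end{itemize}
For $d=1$, $p(1)=1$, $n=1$, constant rate, $\lambda=0$ and $\rho=\infty$, this is the initial condition of \cite{ABGM}.

For every $k\ge0$ the event that $(0,k)$ is ranked has positive probability. Let $\PP_k$ be the law conditioned on it. Under $\PP_k$ the particle $(0,k)$ is a second-class particle in a ZRP started from $k$ particles at the origin, $\nu_\rho$ on $\{z\prec0\}$, and $\nu_\lambda$ on $\{z\succ0\}$. If the coordinates of $n$ are rationally independent, these two sets are the open half-spaces with normal $n$.

Let $X_{z,i}(t)$ be the position of $(z,i)$ at time $t$. Let $N_{z,i}(t)$ be its number of jumps up to time $t$, and put $Y_{z,i}(t)=(X_{z,i}(t)-z)\cdot n$. Throughout, $\delta=1/500$. Our first result concerns the rarefaction fan.

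\begin{thm}\label{thm:fan}
Let $m\cdot n>0$ and $0\le\lambda<\rho\le\infty$. Almost surely, for every ranked particle $(z,i)$ there is $U_{z,i}\in[0,1]$ such that
\begin{equation}\label{eq:speed}
N_{z,i}(t)=U_{z,i}\,t+O(t^{1-\delta}),\qquad X_{z,i}(t)=U_{z,i}\,m\,t+O(t^{1-\delta}).
\end{equation}
Moreover, for every $v>0$,
\begin{equation}\label{eq:law}
\sum_{i\ge0}\PP\big((0,i)\text{ is ranked and }U_{0,i}>v\big)=\mathrm{Leb}\{r\in(\lambda,\rho):j'(r)>v\}.
\end{equation}
\end{thm}

\begin{defn}
The \emph{zero-range speed process} is the array $\{U_{z,i}\}$, indexed by the ranked particles.
\end{defn}

The speed process is a factor of an i.i.d.\ field, so it is translation invariant and ergodic.

\begin{rem}
Let $\rho<\infty$, and choose $k$ with probability proportional to $\PP((0,k)\text{ is ranked})$, as in \cite{BN}. Then \eqref{eq:law} says that the second-class particle has velocity $j'(r)m$, with $r$ uniform on $(\lambda,\rho)$. For the constant rate with $\lambda=0$ and $\rho=\infty$, it says that $\sum_i\PP(U_{0,i}>v)=(1-\sqrt v)/\sqrt v$ for $0<v\leq 1$. So this formula of \cite{G,ABGM} holds in every dimension and for every jump law.
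\end{rem}

When the stronger particles are placed ahead of the weaker ones, the interface is a shock.

\begin{thm}\label{thm:shock}
Let $m\cdot n<0$ and $0\le\lambda<\rho<\infty$. Almost surely, \eqref{eq:speed} holds for every ranked particle, with
\[
U_{z,i}=\bar q:=\frac{j(\rho)-j(\lambda)}{\rho-\lambda}.
\]
\end{thm}

Now suppose that $m\cdot n=0$ and $0<\lambda<\rho<\infty$. Put $\sigma^2=\sum_zp(z)(z\cdot n)^2>0$. Let $\varrho$ be the smooth, strictly decreasing solution of
\begin{equation}\label{eq:ode}
\sigma^2\,(j\circ\varrho)''(\xi)+\xi\varrho'(\xi)=0,\qquad\varrho(-\infty)=\rho,\quad\varrho(+\infty)=\lambda,
\end{equation}
which we construct in Section \ref{sec:orth}. Put $\beta(\xi)=j'(\varrho(\xi))$, and define
\begin{equation}\label{eq:sde}
d\cY_t=\sigma\sqrt{\beta(\cY_t/\sqrt t)}\,dB_t,\quad\cY_0=0,\qquad\cN_t=\int_0^t\beta(\cY_s/\sqrt s)\,ds,
\end{equation}
where $B$ is a Brownian motion. The diffusion coefficient is bounded and bounded away from zero, so $\cY$ exists and is unique in law \cite[Exercise 7.3.3]{SV}.

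\begin{thm}\label{thm:orth}
Let $m\cdot n=0$ and $0<\lambda<\rho<\infty$, and fix $k\geq0$. Under $\PP_k$, as $T\to\infty$,
\[
\Big(\frac{Y_{0,k}(Tt)}{\sqrt T},\ \frac{N_{0,k}(Tt)}{T}\Big)_{t\ge0}\ \Longrightarrow\ (\cY_t,\cN_t)_{t\ge0},
\]
for the topology of locally uniform convergence. In particular $X_{0,k}(T)/T$ converges in law to $\cN_1m$, and $\cN_1$ is not constant. With probability one, $N_{0,k}(t)/t$ has no limit.
\end{thm}

Theorem \ref{thm:orth} includes the case $m=0$. For $m\ne0$ the three theorems give a criterion.

\begin{cor}
Let $m\neq0$ and $0<\lambda<\rho<\infty$. If $m\cdot n\ne0$, then almost surely every ranked particle has a speed. If $m\cdot n=0$, then almost surely none has.
\end{cor}

\begin{rem}
We do not determine the joint law of several speeds. In particular we do not know whether the convoys found in \cite{AAV,ABGM} occur for $d\ge2$. Concavity of $g$ is essential to our proof, and the exponent $\delta$ is not optimal.
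\end{rem}

\section{mass transport}\label{sec:mt}

Constants $C,c>0$ may depend on $p,g,n,\lambda,\rho$, and may change from line to line.

We use the Harris construction. Each site has a Poisson clock of rate one. Each ring carries a mark $\vartheta$, uniform on $(0,1)$, and a displacement with law $p$. If $g(k)<\vartheta\le g(k+1)$, the particle with exactly $k$ stronger particles at that site jumps, provided there is one. Let $\F_t$ be generated by the initial condition and the rings up to time $t$. For the ZRP this is the basic coupling, in which $x$ emits a particle if $\vartheta\le g(\eta_x)$. It preserves the order of two configurations, and on a finite torus it does not increase their $\ell^1$ distance.

The state of a site $x$ up to time $T$ is determined along chains of rings with decreasing times, whose consecutive sites are within the range of $p$. Almost surely there is no infinite chain. For a suitable $C_1$ and all $T\geq1$, a chain from $x$ reaches distance $C_1T$ with probability at most $e^{-T}$. We call this \emph{finite propagation}.

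Let $q_{z,i}(t)\in[0,1]$ be the jump rate of $(z,i)$ at time $t$. Then $N_{z,i}-\int q_{z,i}$ and $X_{z,i}-mN_{z,i}$ are martingales. The successive displacements of a particle are i.i.d.\ with law $p$, so $X_{z,i}(t)-mN_{z,i}(t)=O(t^{2/3})$ almost surely. Hence the second statement in \eqref{eq:speed} follows from the first.

Suppose that $F_{z,i}$ is a quantity attached to the particle $(z,i)$ in a way that commutes with translations. Define
\[
\M[F]=\E\sum_{i:\,(0,i)\text{ ranked}}F_{0,i}.
\]
Thus $\M$ is a measure of total mass $\rho-\lambda$, and each $\PP_k$ is bounded by a multiple of it. We drop the index of the particle under $\M$, and write $\|\cdot\|$ for the norm of $L^2(\M)$. By translation invariance, for $F\ge0$ and any $t$,
\begin{equation}\label{eq:mtp}
\M[F]=\E\sum_{(z,i)\text{ ranked}:\ X_{z,i}(t)=0}F_{z,i}.
\end{equation}

For $y\in\R$, let $\eta^y(t)$ count the first-class particles together with the ranked particles that start in $\{z:z\cdot n<-y\}$. This is a ZRP, started from $\nu_\rho$ on that half-space and from $\nu_\lambda$ elsewhere. The first-class particles alone form a stationary ZRP, and so do all the particles together. Therefore \eqref{eq:mtp} gives
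\begin{align}
\M[Y(t)>y]&=\E\,\eta^y_0(t)-\lambda,\label{eq:dens}\\
\M[q(t);\,Y(t)>y]&=\E\,g(\eta^y_0(t))-j(\lambda),\label{eq:cur}\\
\M[q(t)]&=j(\rho)-j(\lambda)\le1.\label{eq:tot}
\end{align}
In particular,
\begin{equation}\label{eq:YN}
\|Y(t)-(m\cdot n)N(t)\|^2\le C\,\M[N(t)]\le Ct.
\end{equation}

The next lemma is known \cite{BS}. We include the short proof.

\begin{lem}\label{lem:conc}
We have $j''(r)<0$ for all $r>0$.
\end{lem}

\begin{proof}
Differentiation gives $\partial_r^2\nu_r(k)=\nu_r(k)Q(k)$, where $Q$ is a quadratic polynomial with positive leading coefficient. Since $\nu_r$ has mass $1$ and mean $r$, the polynomial $Q$ is orthogonal to all affine functions. So it changes sign twice on $\N_0$, and has two positive roots. Let $l$ be the affine function that agrees at these roots with the linear interpolation of $g$. By concavity $(g-l)Q\le0$. This product is not identically zero, since $g$ is bounded and $g(0)\neq g(\infty)$. Hence $j''(r)=\sum_k\nu_r(k)Q(k)(g-l)(k)<0$.
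\end{proof}

\section{the flux out of equilibrium}\label{sec:flux}

Let $\T=(\Z/L\Z)^d$ with $L$ large. For a law $\mu$ on $\N_0^{\T}$ put
\[
\pi_x(\eta)=\mu(\eta+\dd_x)\,g(\eta_x+1),\qquad
D_x(\mu)=\sum_zp(z)\sum_\eta\big(\sqrt{\pi_x(\eta)}-\sqrt{\pi_{x+z}(\eta)}\big)^2 .
\]
The functional $D_x$ is convex, and $\sum_xD_x$ is the Dirichlet form of the ZRP. Let $\mu_t$ be the law at time $t$ of a ZRP on $\T$ with $r|\T|$ particles on average. The relative entropy of $\mu_t$ with respect to $\nu_1$ decreases at rate at least $\sum_xD_x(\mu_t)$; see \cite[Appendix 1]{KL}. Since $-\log\nu_1(k)\le C(1+k)$, it is initially at most $C(1+r)|\T|$. Thus
\begin{equation}\label{eq:diss}
\int_0^\infty\sum_xD_x(\mu_t)\,dt\le C(1+r)|\T|.
\end{equation}

Given $\ell\le L$, a bar denotes the average over the block $\{0,e_1,\dots,(\ell-1)e_1\}$. So $\bar\eta$ and $\bar g$ are the averages of $\eta_x$ and $g(\eta_x)$. We need a one-block estimate with a polynomial error.

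\begin{lem}\label{lem:block}
Suppose that $D_x(\mu)\le\gamma$ for all $x$, and put $\varepsilon=\ell\sqrt\gamma+1/\ell$. Then
\[
\E_\mu\big(\bar g-j(\bar\eta)\big)_+\le C\varepsilon^{1/14}\big(1+\E_\mu\bar\eta\big),\qquad
\E_\mu\big|\bar g-j(\bar\eta)\big|\le C\varepsilon^{1/14}\big(1+\E_\mu\overline{\eta^2}\big).
\]
\end{lem}

\begin{proof}
We may assume that $\varepsilon\le1$. Put $\theta=\varepsilon^{1/14}$.

\textbf{Step 1: an approximate balance equation.} The vector $e_1$ is an integer combination of points in the support of $p$. By the triangle inequality, $\|\sqrt{\pi_x}-\sqrt{\pi_y}\|_{\ell^2}\le C\ell\sqrt\gamma$ for $x,y$ in the block. Each $\pi_x$ has mass at most one, so $\|\pi_x-\pi_y\|_{\ell^1}\le C\ell\sqrt\gamma$. That is, for bounded $G$,
\begin{equation}\label{eq:exch}
\big|\E_\mu[g(\eta_x)G(\eta-\dd_x)]-\E_\mu[g(\eta_y)G(\eta-\dd_y)]\big|\le C\ell\sqrt\gamma\,\|G\|_\infty .
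\end{equation}
For a bounded function $F$ on $\N_0$, set $F(-1)=0$ and
\[
\Delta_F(\eta)=\frac1{\ell^2}\sum_{x,y}\big(g(\eta_y)F(\eta_y-1)-g(\eta_x)F(\eta_y)\big),
\]
where $x$ and $y$ run over the block. Removing one particle changes $\Delta_F$ by at most $C\|F\|_\infty/\ell$. Apply \eqref{eq:exch} with $G(\eta)=F(\eta_y)\Delta_F(\eta)$, and sum over $x\ne y$. The terms $x=y$ contribute at most $C\|F\|_\infty^2/\ell$ to $\E_\mu\Delta_F^2$. We obtain
\begin{equation}\label{eq:Delta}
\E_\mu\Delta_F^2\le C\varepsilon\|F\|_\infty^2 .
\end{equation}

\textbf{Step 2: test functions.} Let $\mathcal G$ consist of $j(1/\theta)$ and the multiples of $\theta$ in $(0,j(1/\theta))$. Fix $\varphi=j(r)\in\mathcal G$, so that $r\le1/\theta$ and $\varphi\ge c\theta$. Write $\nu$ for the marginal of $\nu_r$, and let $k_0$ be its mode. The ratios $\nu(k+1)/\nu(k)=\varphi/g(k+1)$ are non-increasing. Hence
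\[
\nu[k,\infty)\le\frac{\nu(k)}{\nu(k_0)}\quad(k\ge k_0),\qquad\nu[0,k]\le\frac{\nu(k)}{\nu(k_0)}\quad(k\le k_0).
\]
Also $k_0\le2r$, because $\nu$ increases up to $k_0$, and $\nu(k_0)\ge c\theta$ by Markov's inequality. It follows that $\nu$ has second moment at most $2\sum_kk\,\nu[k,\infty)\le C\theta^{-2}$.

Put $h(k)=\min(k,\theta^{-3})$, so that $r-C\theta\le\nu(h)\le r$. Define
\[
F_\varphi(k)=\frac1{\varphi\,\nu(k)}\sum_{i>k}\big(h(i)-\nu(h)\big)\nu(i).
\]
The sum is non-negative, and it is at most $\theta^{-3}\min(\nu[0,k],\nu(k,\infty))$. So $0\le F_\varphi\le C\theta^{-5}$. Direct substitution gives $g(k)F_\varphi(k-1)-\varphi F_\varphi(k)=h(k)-\nu(h)$. Averaging over the block, we find
\begin{equation}\label{eq:stein}
\bar h-\nu(h)=\Delta_{F_\varphi}+(\bar g-\varphi)\bar F_\varphi .
\end{equation}

\textbf{Step 3: conclusion.} Let $\mathfrak e=C\theta+\sum_{\varphi\in\mathcal G}|\Delta_{F_\varphi}|$. By \eqref{eq:Delta}, $\E_\mu\mathfrak e\le C\theta+C\theta^{-6}\sqrt\varepsilon\le C\theta$. By \eqref{eq:stein}, for every $j(r)\in\mathcal G\cup\{0\}$,
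\[
\bar g\ge j(r)\ \Rightarrow\ \bar\eta\ge r-\mathfrak e,
\]
and for every $j(r)\in\mathcal G$,
\[
\bar g\le j(r)\ \Rightarrow\ \bar h\le r+\mathfrak e .
\]
If $\bar g\ge j(1/\theta)$, the first implication gives $|\bar g-j(\bar\eta)|\le1\le\theta(\bar\eta+\mathfrak e)$. Otherwise $\bar g$ lies between two consecutive points of $\mathcal G\cup\{0\}$. These differ by at most $\theta$, and $j$ is $1$-Lipschitz, so
\[
-\theta-\mathfrak e-(\bar\eta-\bar h)\ \le\ \bar g-j(\bar\eta)\ \le\ \theta+\mathfrak e .
\]
Finally $\bar\eta-\bar h\le\theta^3\,\overline{\eta^2}$. Taking expectations proves both bounds.
\end{proof}

\begin{prop}\label{prop:flux}
Let $\eta(t)$ be a ZRP on $\Z^d$ with a translation-invariant initial law of density $r<\infty$, and let $s\ge1$. Then
\begin{equation}\label{eq:fluxa}
\frac1s\int_0^s\E\,g(\eta_0(t))\,dt\le j(r)+C(1+r)^2s^{-1/56}.
\end{equation}
If the initial law is stochastically dominated by $\nu_\rho$ with $\rho<\infty$, and $\ell=\lceil s^{1/4}\rceil$, then
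\begin{equation}\label{eq:fluxb}
\frac1s\int_0^s\E\big|\bar g(t)-j(\bar\eta(t))\big|\,dt\le Cs^{-1/56}.
\end{equation}
\end{prop}

\begin{proof}
Restrict the initial configuration to a cube of side $L$, and run the ZRP on $\T$. Let $\mu$ be its law, averaged over $t\in[0,s]$ and over all translations of $\T$. By \eqref{eq:diss} and convexity, $D_x(\mu)\le C(1+r)/s$ for all $x$. Apply Lemma \ref{lem:block} with $\ell=\lceil s^{1/4}\rceil$, so that $\varepsilon\le C\sqrt{1+r}\,s^{-1/4}$. Its first bound and the inequality $\E_\mu j(\bar\eta)\le j(r)$ give \eqref{eq:fluxa} on the torus. Domination by $\nu_\rho$ is preserved by the dynamics, so its second bound gives \eqref{eq:fluxb} on the torus. The integrands are bounded and local. By finite propagation we may let $L\to\infty$.
\end{proof}

\section{the energy inequality}\label{sec:energy}

The results of this section hold for every $n$. The key point is that a set of particles does best when it has priority over all others.

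\begin{lem}\label{lem:subset}
Let $A$ be an $\F_t$-measurable set of ranked particles, chosen in a way that commutes with translations. Suppose that $\alpha=\M[A]<\infty$. Then for $s\ge1$,
\[
\frac1s\,\M[N(t+s)-N(t);A]\le j(\lambda+\alpha)-j(\lambda)+C(1+\alpha)^2s^{-1/56}.
\]
\end{lem}

\begin{proof}
Call a particle \emph{selected} if it is first-class or belongs to $A$. Let $\zeta$ count the selected particles. By \eqref{eq:mtp}, $\zeta(t)$ has a translation-invariant law of density $\lambda+\alpha$. We construct a ZRP $\hat\zeta$ with $\hat\zeta(t)=\zeta(t)$ that makes at least as many jumps from every site.

After time $t$, generate the displacements from stacks. Each site has two independent stacks of i.i.d.\ displacements with law $p$. The $i$-th selected particle to leave the site uses the $i$-th entry of the first stack. Unselected particles use the second stack. This does not change the law of the process.

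At a given time, the marks $\vartheta$ that would move a selected particle from $x$ form $\zeta_x$ of the intervals $(g(k),g(k+1)]$. Since $g$ is concave, their total length $a_x$ is at most $g(\zeta_x)$. Rearrange $(0,1)$ by a piecewise translation that sends their union onto $(0,a_x]$, and let $\hat\vartheta$ be the image of the mark. The rearrangement is predictable and preserves Lebesgue measure. So, given $\F_t$ and the stacks, the rings with marks $\hat\vartheta$ are again independent Poisson processes with uniform marks. Let $\hat\zeta$ emit a particle from $x$ at each ring with $\hat\vartheta\le g(\hat\zeta_x)$. Its $i$-th emission from $x$ uses the $i$-th entry of the first stack. Then $\hat\zeta$ is a ZRP.

Let $o_x$ and $\hat o_x$ count the jumps of $\zeta$ and $\hat\zeta$ from $x$ since time $t$. We claim that $o_x\le\hat o_x$ at all times. Consider a ring at $x$ at which $\zeta$ jumps, and just before which $o_x=\hat o_x$. Suppose that $o_y\le\hat o_y$ at that moment for all $y$ within the range of $p$ from $x$. Then $\hat\zeta$ has received at $x$ every arrival that $\zeta$ has, so $\hat\zeta_x\ge\zeta_x$. Hence $\hat\vartheta\le a_x\le g(\zeta_x)\le g(\hat\zeta_x)$, and $\hat\zeta$ jumps too. Thus every ring that violates the claim is preceded by one at a nearby site. There is no infinite chain of rings, so the claim holds.

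By \eqref{eq:mtp}, $\E\,o_0(t+s)=sj(\lambda)+\M[N(t+s)-N(t);A]$. The lemma follows on bounding $\E\,\hat o_0(t+s)$ by \eqref{eq:fluxa}.
\end{proof}

Define the \emph{predicted rate} of a ranked particle by
\[
w(t,s)=s^{-1}\,\E[N(t+s)-N(t)\mid\F_t]\in[0,1].
\]
By \eqref{eq:tot}, $\M[w(t,s)]\le1$. For $v>0$ put
\begin{equation}\label{eq:J}
J(v)=\int_\lambda^\rho(j'(r)-v)_+\,dr=\sup_{\lambda\le r<\rho}\big(j(r)-j(\lambda)-v(r-\lambda)\big),
\end{equation}
and let
\[
\En=\int_\lambda^\rho j'(r)^2\,dr=2\int_0^1J(v)\,dv\le1 .
\]

\begin{prop}[Energy inequality]\label{prop:energy}
For all $t\ge0$ and $s\ge1$,
\[
\|w(t,s)\|^2\le\En+Cs^{-1/112}.
\]
\end{prop}

\begin{proof}
Write $w=w(t,s)$. For $v\in(0,1]$, the set $A=\{w>v\}$ has mass $\alpha\le\min(1/v,\rho-\lambda)$. By Lemma \ref{lem:subset} and \eqref{eq:J},
\[
\M[(w-v)_+]=\M[w;A]-v\alpha\le J(v)+Cv^{-2}s^{-1/56}.
\]
Use this for $v\ge s^{-1/112}$, and use $\M[(w-v)_+]\le1$ for smaller $v$. Since $w^2=2\int_0^1(w-v)_+\,dv$, the result follows.
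\end{proof}

The predicted rates determine the trajectory up to a small error. Given $s\geq1$, put $\tilde w(t)=w(s\lfloor t/s\rfloor,s)$.

\begin{lem}\label{lem:pred}
If $T$ is a multiple of $s$, then
\[
\Big\|\sup_{t\le T}\Big|N(t)-\int_0^t\tilde w\Big|\,\Big\|\le C\sqrt{Ts}.
\]
\end{lem}

\begin{proof}
Let $I$ be the increment of $N$ over an interval $[ks,(k+1)s]$. The jump rate is at most one, so $\E I^2\le(1+2s)\E I$, and $\M[I^2]\le3s^2$ by \eqref{eq:tot}. At multiples of $s$, the process $N-\int\tilde w$ is a martingale. Doob's inequality therefore gives the bound at these times. Both $N$ and $\int\tilde w$ are non-decreasing, so intermediate times add at most $s\max_kw(ks,s)$. The square of the norm of this term is at most $s^2\sum_k\M[w(ks,s)]\le Ts$.
\end{proof}

\section{speeds in the rarefaction fan}\label{sec:fan}

In this section $m\cdot n>0$, and we scale $n$ so that $m\cdot n=1$. We first show that the average velocities attain the energy bound.

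\begin{lem}\label{lem:lower}
For all $T>0$ and $v>0$, we have $\M[(Y(T)/T-v)_+]\ge J(v)$. In particular $\|Y(T)/T\|^2\ge\En$.
\end{lem}

\begin{proof}
Fix $r\in(\lambda,\rho)$, and let $\M_r$ refer to the system with $r$ in place of $\rho$. By \eqref{eq:dens} and attractiveness, $\M[Y(T)>y]\ge\M_r[Y(T)>y]$ for every $y$. Integrating over $y>vT$ and using \eqref{eq:tot}, we get
\[
\M[(Y(T)-vT)_+]\ge\M_r[Y(T)-vT]=T\big(j(r)-j(\lambda)-v(r-\lambda)\big).
\]
Take the supremum over $r$. Integration over $v$ gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fan}]
\textbf{Step 1: trajectories are straight.} Let $T=4^k$ and $s=2^k$, and put $\bar w=T^{-1}\int_0^T\tilde w$. By Lemma \ref{lem:pred} and \eqref{eq:YN}, $\|\bar w-Y(T)/T\|\le CT^{-1/4}$. So Lemma \ref{lem:lower} gives $\|\bar w\|^2\ge\En-CT^{-1/4}$. Together with Proposition \ref{prop:energy}, this yields
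\begin{equation}\label{eq:var}
\frac1T\int_0^T\|\tilde w(t)-\bar w\|^2dt=\frac1T\int_0^T\|\tilde w(t)\|^2dt-\|\bar w\|^2\le CT^{-1/224}.
\end{equation}
Let $\Omega_k=\sup_{t\le T}|N(t)-tN(T)/T|$. Then
\[
\Omega_k\le2\sup_{t\le T}\Big|N(t)-\int_0^t\tilde w\Big|+\int_0^T|\tilde w(t)-\bar w|\,dt,
\]
so $\|\Omega_k\|\le CT^{1-1/448}$.

\textbf{Step 2: the speed exists.} Since $\delta<1/448$, the series $\sum_k4^{-2k(1-\delta)}\|\Omega_k\|^2$ converges. Hence $\Omega_k=O(4^{k(1-\delta)})$, $\M$-almost everywhere. Also
\[
\big|4^{-(k-1)}N(4^{k-1})-4^{-k}N(4^k)\big|\le4^{1-k}\,\Omega_k .
\]
So $4^{-k}N(4^k)$ converges to a limit $U$, both in $L^2(\M)$ and almost everywhere, with error $O(4^{-k\delta})$. The bound on $\Omega_k$ now gives $N(t)=Ut+O(t^{1-\delta})$ almost everywhere. We have $U\le1$ because the jump rate is at most one. There are countably many particles, so \eqref{eq:speed} holds almost surely for all of them.

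\textbf{Step 3: the intensity.} Along $T=4^k$, both $\bar w$ and $Y(T)/T$ converge to $U$ in $L^2(\M)$. Proposition \ref{prop:energy} gives $\|U\|^2\le\En$. For $v>0$ the functional $f\mapsto\M[(f-v)_+]$ is continuous on $L^2(\M)$, so Lemma \ref{lem:lower} gives $\M[(U-v)_+]\ge J(v)$. But
\[
2\int_0^1\M[(U-v)_+]\,dv=\|U\|^2\le\En=2\int_0^1J(v)\,dv .
\]
By continuity, $\M[(U-v)_+]=J(v)$ for all $v>0$. Taking right derivatives in $v$ gives \eqref{eq:law}.
\end{proof}

\section{speeds in the shock}\label{sec:shock}

\begin{proof}[Proof of Theorem \ref{thm:shock}]
Scale $n$ so that $m\cdot n=-1$. Let $l(r)=j(\lambda)+\bar q\,(r-\lambda)$ be the chord of $j$ over $[\lambda,\rho]$. By \eqref{eq:dens} and \eqref{eq:cur},
\[
\Gamma(t,y):=\M[q(t)-\bar q;\,Y(t)>y]=\E\big[g(\eta_0^y(t))-l(\eta^y_0(t))\big].
\]
By \eqref{eq:tot}, $\M[q(t)-\bar q]=0$. Put $Z(t)=Y(t)+\bar qt$. This process has drift $\bar q-q(t)$ and bounded jumps, so
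\begin{equation}\label{eq:Z}
\frac{d}{dt}\|Z(t)\|^2\le C-2\,\M[Y(t)(q(t)-\bar q)]=C-2\int_\R\Gamma(t,y)\,dy .
\end{equation}
We must bound the last integral from below.

Fix $T\ge1$. Let $P=C_2T$ with $C_2$ large, and let $\Theta$ be uniform on $[-P/2,P/2)$. Start a ZRP $\eta$ from $\nu_\rho$ on the sites with $z\cdot n+\Theta\in(-P/2,0)+P\Z$, and from $\nu_\lambda$ elsewhere. Its initial law is translation invariant. Take $\ell=\lceil T^{1/4}\rceil$. Let $t\le T$ and $|y|\le P/4$. By finite propagation,
\[
\E\big[\bar g(t)-l(\bar\eta(t))\mid\Theta=y\big]=\frac1\ell\sum_{i<\ell}\Gamma(t,y+i\,e_1\cdot n)+O(e^{-cT}).
\]
The number of jumps of a particle is dominated by a Poisson variable, so $\int_{|y|\ge P/8}|\Gamma(t,y)|\,dy=O(e^{-cT})$. Integrating over $y$, we obtain
\[
\int_\R\Gamma(t,y)\,dy\ge-P\,\E\Big[\big|\bar g(t)-j(\bar\eta(t))\big|+\big(l(\bar\eta(t))-j(\bar\eta(t))\big)_+\Big]-C .
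\]
By concavity, $(l-j)_+(r)$ is at most the distance from $r$ to $[\lambda,\rho]$. The process $\eta$ lies between two stationary processes with laws $\nu_\lambda$ and $\nu_\rho$. Hence the second term has expectation at most $C\ell^{-1/2}$. The time integral of the first term is bounded by \eqref{eq:fluxb}. So \eqref{eq:Z} gives $\|Z(T)\|^2\le CT^{2-1/56}$, and by \eqref{eq:YN},
\[
\|N(T)-\bar qT\|^2\le CT^{2-1/56}.
\]
Let $T_k=k^{1/\delta}$. By Chebyshev's inequality and the Borel--Cantelli lemma, $N(T_k)=\bar qT_k+O(T_k^{1-\delta})$ almost everywhere. Since $N$ is non-decreasing and $T_{k+1}-T_k=O(T_k^{1-\delta})$, the same holds for all times.
\end{proof}

\section{priorities orthogonal to the drift}\label{sec:orth}

In this section $m\cdot n=0$ and $0<\lambda<\rho<\infty$.

\subsection{The profile}

We first solve \eqref{eq:ode}. For a continuous $f:\R\to[\lambda,\rho]$, define $\Phi_f$ by
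\[
\Phi_f'(\xi)=-a\exp\Big(-\int_0^\xi\frac{x\,dx}{\sigma^2j'(f(x))}\Big),\qquad\Phi_f(-\infty)=j(\rho),\quad\Phi_f(+\infty)=j(\lambda).
\]
These conditions determine $a>0$. On $[\lambda,\rho]$ the function $j'$ lies between two positive constants, so $\Phi_f'$ satisfies Gaussian bounds uniformly in $f$. Hence $f\mapsto j^{-1}\circ\Phi_f$ is continuous and compact for the uniform norm. By Schauder's theorem it has a fixed point $\varrho$. This function solves \eqref{eq:ode}, it satisfies $\varrho'<0$, and each of its derivatives is $O(e^{-c\xi^2})$. The function $u=\varrho(y/\sqrt t)$ solves
\begin{equation}\label{eq:pde}
\partial_tu=\tfrac12\sigma^2\,\partial_y^2\,j(u).
\end{equation}
The next proposition applies to any such $\varrho$, so it also shows that $\varrho$ is unique.

\begin{prop}\label{prop:profile}
For every $\xi\in\R$, as $T\to\infty$,
\[
\M[Y(T)>\xi\sqrt T]\to\varrho(\xi)-\lambda,\qquad\M[q(T);\,Y(T)>\xi\sqrt T]\to j(\varrho(\xi))-j(\lambda).
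\]
\end{prop}

\begin{proof}
We apply the relative entropy method to a periodic system with a smoothed interface. Fix $\epsilon\in(0,1)$. Constants in Steps 1 and 2 may depend on $\epsilon$.

\textbf{Step 1: the periodic system.} Let $\ell=\lceil T^{1/8}\rceil$ and $P=\lceil C_2T\rceil$, with $C_2$ large. Choose $n'\in\mathbb Q^d$ with $|n'-n|\le T^{-2}$. Choose a multiple $L\ge P$ of $\ell$ such that $Ln'\in P\Z^d$. Then $x\cdot n'$ is well defined modulo $P$ for $x\in\T$. Let $\xi_x\in[-P/2,P/2)$ be its representative, and fold it:
\[
y_x=\xi_x\ \text{ if }|\xi_x|\le P/4,\qquad y_x=\operatorname{sgn}(\xi_x)P/2-\xi_x\ \text{ otherwise.}
\]
Write $\langle f_x\rangle=L^{-d}\sum_xf_x$. Along a coordinate direction that is not orthogonal to $n$, the values $\xi_x$ form an arithmetic progression modulo $P$. So averages of functions of $\xi_x/\sqrt T$ are Riemann sums.

For $0\le t\le T$ put
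\[
u_x=\varrho\Big(\frac{y_x}{\sqrt{t+\epsilon T}}\Big),\qquad\varphi_x=j(u_x),\qquad b_x=\frac1{\varphi_x}\sum_zp(z)(\varphi_{x-z}-\varphi_x).
\]
Let $\omega_x=\exp(-c_0y_x^2/T)$ with $c_0$ small. Then $\langle\omega_x\rangle$ is of order $T^{-1/2}$. Use Taylor's formula, equation \eqref{eq:pde}, and the bound $|m\cdot n'|\le CT^{-2}$. For $x'$ within distance $\ell$ of $x$, they give
\begin{equation}\label{eq:b}
|b_{x'}|\le\frac{C\omega_x}T,\qquad\Big|b_x-\frac{\partial_tu_x}{\varphi_x}\Big|\le\frac{C\omega_x}{T^{3/2}},\qquad|b_{x'}-b_x|\le\frac{C\ell\omega_x}{T^{3/2}},\qquad|u_{x'}-u_x|\le\frac{C\ell}{\sqrt T}.
\end{equation}
The folds at $|\xi_x|=P/4$ do not affect these bounds, because the derivatives of $\varrho$ are exponentially small in $T$ there.

\textbf{Step 2: the entropy.} Let $\nu^t$ be the product measure with densities $u_x$ at time $t$. Let $\mu_t$ be the law of the ZRP on $\T$ started from $\nu^0$. It is dominated by $\nu_\rho$. Put $H(t)=L^{-d}\mathrm{Ent}(\mu_t\,|\,\nu^t)$, so that $H(0)=0$. Yau's inequality \cite[Chapter 6]{KL} bounds the derivative of the relative entropy by $\E_{\mu_t}[L^*\mathbf 1-\partial_t\log\nu^t]$, where $L^*$ is the adjoint of the generator with respect to $\nu^t$. For our measures it reads
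\[
H'(t)\le\E_{\mu_t}\Big\langle b_x\,g(\eta_x)-j'(u_x)\frac{\partial_tu_x}{\varphi_x}(\eta_x-u_x)\Big\rangle .
\]
Let $\bar g_x$ and $\bar\eta_x$ be the averages over the block translated to $x$. Note that $\langle b_x\varphi_x\rangle=0$. By \eqref{eq:b}, the right side is at most
\[
\E_{\mu_t}\big\langle b_x\big(\bar g_x-j(u_x)-j'(u_x)(\bar\eta_x-u_x)\big)\big\rangle+C\ell T^{-2}.
\]
Put $\psi_x=\min(|\bar\eta_x-u_x|,|\bar\eta_x-u_x|^2)$. Since $j$ is smooth and Lipschitz,
\begin{equation}\label{eq:H}
H'(t)\le\frac CT\,\E_{\mu_t}\big\langle\omega_x|\bar g_x-j(\bar\eta_x)|\big\rangle+\frac CT\,\E_{\mu_t}\langle\omega_x\psi_x\rangle+C\ell T^{-2}.
\end{equation}

To bound the first term, average the translates of $\mu_t$ over $t\in[0,T]$ and over $x$, with weights $\omega_x$. The total weight is of order $T^{1/2}L^d$. By \eqref{eq:diss} and convexity, the averaged law has $D_x\le CT^{-1/2}$ for all $x$.  So Lemma \ref{lem:block} applies with $\varepsilon\le CT^{-1/8}$. It shows that the integral of the first term over $[0,T]$ is $o(T^{-1/2})$.

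We turn to the second term. Under $\nu^t$ the occupation numbers are independent and have uniformly bounded exponential moments. The mean of $\bar\eta_x$ is within $C\ell/\sqrt T\le C\ell^{-1/2}$ of $u_x$. So Bernstein's inequality gives $\E_{\nu^t}\exp(c\ell\psi_x)\le C$ for a small $c$. By Jensen's inequality, $\log\E_{\nu^t}\exp(c\ell\omega_x\psi_x)\le C\omega_x$. Split the blocks into $\ell$ families of disjoint blocks, and apply the entropy inequality to each family. This gives
\[
\E_{\mu_t}\langle\omega_x\psi_x\rangle\le CH(t)+C\langle\omega_x\rangle/\ell .
\]
Thus \eqref{eq:H} implies $H(t)\le CT^{-1}\int_0^tH+o(T^{-1/2})$, uniformly in $t\le T$. By Gronwall's lemma, $H(T)=o(T^{-1/2})$.

\textbf{Step 3: removing the smoothing.} Let $G\geq0$ be continuous with compact support, and put $G_x=G(\xi_x/\sqrt T)$. Let $f$ be either $g$ or the identity on $\N_0$. For small $\tau>0$, the entropy inequality gives
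\[
\big|\big\langle G_x\big(\E_{\mu_T}f(\eta_x)-\E_{\nu^T}f(\eta_x)\big)\big\rangle\big|\le H(T)/\tau+C\tau\langle G_x^2\rangle .
\]
Letting $T\to\infty$ and then $\tau\to0$ shows that the left side is $o(T^{-1/2})$.

Let $\eta'$ be the ZRP on $\T$ started from $\nu_\rho$ on $\{\xi_x<0\}$ and from $\nu_\lambda$ elsewhere. Couple it with $\eta$ by quantiles at time zero, and by the basic coupling afterwards. For large $T$ the mean $\ell^1$ distance per site is initially at most $C\sqrt{\epsilon/T}$, with $C$ independent of $\epsilon$. It does not increase. Since $f$ is $1$-Lipschitz,
\begin{equation}\label{eq:close}
\limsup_{T\to\infty}\sqrt T\,\big|\big\langle G_x\big(\E f(\eta'_x(T))-\E_{\nu^T}f(\eta_x)\big)\big\rangle\big|\le C\|G\|_\infty\sqrt\epsilon .
\end{equation}

Let $\phi_T(y)=\E f(\eta^y_0(T))$. This is non-increasing in $y$. Suppose that $G_x\ne0$. Within distance $C_1T$ of $x$, the initial law of $\eta'$ lies between the translates of those of $\eta^{\xi_x+1}$ and $\eta^{\xi_x-1}$. By attractiveness and finite propagation,
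\[
\phi_T(\xi_x+1)-o(1)\le\E f(\eta_x'(T))\le\phi_T(\xi_x-1)+o(1).
\]
Insert this in \eqref{eq:close}, with $G$ supported in a short interval just to the left or just to the right of $\xi$. Let $\epsilon\to0$, and then shrink the interval. We find that $\phi_T(\xi\sqrt T)\to\E_{\nu_{\varrho(\xi)}}f(\eta_0)$. By \eqref{eq:dens} and \eqref{eq:cur}, this is the claim.
\end{proof}

\subsection{The invariance principle}

Proposition \ref{prop:profile} gives the \emph{mean} jump rate of the particles at a given position. The energy inequality shows that almost all of them have this rate.

\begin{proof}[Proof of Theorem \ref{thm:orth}]
\textbf{Step 1: the rate is a function of the position.} Put $\hat w(t)=\beta(Y(t)/\sqrt t)$. By Proposition \ref{prop:profile}, the image of $\M$ under $Y(t)/\sqrt t$ converges weakly to $-d\varrho$. The image of $q(t)\M$ converges weakly to $-\beta\,d\varrho$. No mass is lost in either limit, by \eqref{eq:tot}. Hence
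\[
\|\hat w(t)\|^2\to\En,\qquad\M[q(t)\hat w(t)]\to\En .
\]
Fix $s\ge1$. Since $\beta$ is Lipschitz,
\begin{equation}\label{eq:slow}
\sup_{t\le t'\le t+s}\M\big[|\hat w(t')-\hat w(t)|\big]\to0\qquad\text{as }t\to\infty.
\end{equation}
As $\hat w(t)$ is $\F_t$-measurable, it follows that
\[
\M[w(t,s)\hat w(t)]=\frac1s\int_t^{t+s}\M[q(t')\hat w(t)]\,dt'\to\En .
\]
Expanding the square and using Proposition \ref{prop:energy}, we get
\[
\limsup_{t\to\infty}\|w(t,s)-\hat w(t)\|^2\le(\En+Cs^{-1/112})-2\En+\En=Cs^{-1/112}.
\]
Combine this with \eqref{eq:slow} and Lemma \ref{lem:pred}. Let $T\to\infty$, and then $s\to\infty$. We obtain
\begin{equation}\label{eq:Nint}
\frac1T\sup_{t\le T}\Big|N(t)-\int_0^t\beta\big(Y(t')/\sqrt{t'}\big)\,dt'\Big|\to0\quad\text{in }L^1(\M).
\end{equation}
The same convergence holds in probability under each $\PP_k$.

\textbf{Step 2: the limit.} Work under $\PP_k$. The process $Y(T\cdot)/\sqrt T$ is a martingale with jumps of size $O(T^{-1/2})$. Its predictable quadratic variation is $\sigma^2T^{-1}\int_0^{Tt}q$. This is Lipschitz in $t$, and it differs from $\sigma^2N(Tt)/T$ by a martingale that tends to zero. So the pair in the theorem is tight. Any limit point $(\cY,\cN)$ is continuous, and $\cY$ is a martingale with quadratic variation $\sigma^2\cN$. By \eqref{eq:Nint} and dominated convergence, $\cN_t=\int_0^t\beta(\cY_s/\sqrt s)\,ds$. Thus $\cY$ solves \eqref{eq:sde}, and uniqueness in law gives the convergence.

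\textbf{Step 3: there is no speed.} The function $\beta$ is strictly increasing. If $\cN$ were linear on $[0,1]$, then $\cY_t/\sqrt t$ would be constant on $(0,1]$. This is impossible, because $\cY$ has positive quadratic variation. So almost surely $\cN$ is not linear on $[0,1]$. The convergence implies that $\cN_t$ has the law of $t\cN_1$, so $\cN_1$ is not constant.

Let $E$ be the event that $N(t)/t$ converges. On $E$, we have $T^{-1}\sup_{t\le1}|N(Tt)-tN(T)|\to0$. By Fatou's lemma and the portmanteau theorem, for every $\tau>0$,
\[
\PP_k(E)\le\PP\Big(\sup_{t\le1}|\cN_t-t\cN_1|\le\tau\Big).
\]
The right side tends to zero with $\tau$, so $\PP_k(E)=0$.
\end{proof}

Since $X(t)-mN(t)=o(t)$ almost surely, for $m\ne0$ a particle has a speed exactly when $N(t)/t$ converges. This proves the corollary.

\end{document}
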